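\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\sd}{\mathbf{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Discrete Wigner measures at a curved boundary: a majority rule for reflection and optimal filtering of finite difference waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
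\maketitle

\begin{abstract}
We study how solutions of the five-point wave equation in a smooth planar domain are reflected when their wavelength is comparable to the mesh size. At that scale the boundary is a staircase, and it splits a ray into many aliased rays. We prove that the Wigner measure of an arbitrary sequence of quasimodes cannot be reflected unless it occupies at least half of them. We deduce that Lions' multiplier condition gives uniform boundary observability for all eigenvalues below $\gamma/h^2$ if and only if $\gamma<4$. This extends Zuazua's theorem from the square to curved domains, convex or not. The same estimate follows for two-grid data with any mesh ratio $1/N$, $N\geq3$. We also show that the geometric control condition is not necessary at the scale of the grid: in a strictly convex domain, such waves are uniformly observable from a compact subset of the interior.
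\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the problem: numerical waves in a curved domain}

Let $\Omega\subset\R^2$ be a bounded connected open set with $C^{1,1}$ boundary, and let $\nu$ be its \emph{inward} unit normal. A unit vector is \textbf{rational} if it is proportional to an element of $\Z^2$, and a point $x\in\partial\Omega$ is rational if $\nu(x)$ is. We always assume that tangencies with the grid are finite in number:
\begin{equation}
\{\nu=\nu_0\}\text{ has finitely many connected components, for each rational }\nu_0. \tag{\textbf{FT}}\label{FT}
\end{equation}
Convex domains and real analytic domains have this property.

Set $\Omega_h:=\{n\in\Z^2:hn\in\Omega\}$ and extend functions on $\Omega_h$ by zero. The five-point Laplacian and its symbol are
\[
Pu(n):=4u(n)-\sum_{|n'-n|=1}u(n'),\qquad p(\xi):=4-2\cos\xi_1-2\cos\xi_2 .
\]
For $u\in\ell^2(\Omega_h)$ we write $Pu=P_hu-\partial_hu$, where $P_hu$ is supported in $\Omega_h$ and $\partial_hu$ outside it. Thus $h^{-2}P_h$ is the Dirichlet Laplacian of the scheme, and $h^{-1}\partial_hu$ is the \textbf{discrete normal derivative}. The semi-discrete wave equation
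\begin{equation}
u''+h^{-2}P_hu=0\label{wave}
\end{equation}
conserves the energy $\mathcal{E}(u):=h^2\|u'\|^2+\la P_hu,u\ra$, where $\|\cdot\|$ is the norm of $\ell^2(\Z^2)$.

Given open sets $\cO,\omega\subset\R^2$, a class of solutions is \textbf{uniformly observable} if there are $T,C,h_0>0$ such that, for $h\leq h_0$, its members satisfy
\begin{equation}
\mathcal{E}(u)\leq C\int_0^T\Big(h^{-1}\|\partial_hu\|_{\cO}^2+h^2\|u'\|_\omega^2\Big)dt .\label{obs}
\end{equation}
Here $\|\cdot\|_{\cO}$ is the $\ell^2$ norm over the nodes with $hn\in\cO$. By duality, this is the estimate that keeps numerical controls bounded as $h\to0$; see \cite{Z05,EZ}.

For the continuous equation, observability follows from the geometric control condition of Bardos, Lebeau and Rauch \cite{BLR}. It holds in particular under \textbf{Lions' condition} \cite{Li}:
\begin{equation}
\cO\supset\{x\in\partial\Omega:(x-x_0)\cdot\nu(x)\leq0\}\quad\text{for some }x_0\in\R^2. \tag{\textbf{L}}\label{L}
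\end{equation}
The scheme, however, has waves of zero group velocity, and these must be \textbf{filtered} out. We denote by $\mathcal{F}_h(I)$ the class of solutions whose data lie in the spectral subspace of $P_h$ associated with $I\subset[0,8]$.

After the one-dimensional work \cite{InZ}, Zuazua \cite{Z99} proved that $\mathcal{F}_h([0,\gamma])$, $\gamma<4$, is uniformly observable from two adjacent sides of a square. Ignat and Zuazua \cite{IZ} treated Glowinski's two-grid data \cite{Gl} with mesh ratio $1/4$, also on the square. For finite elements on general domains, the results of Ervedoza \cite{Er} and Miller \cite{Mi12} require a cut-off $\gamma$ that tends to zero as a power of $h$. General geometries are among the open problems of the survey \cite{Z05}. We address the following questions.\medskip

\textbf{A.} How does a curved boundary reflect numerical waves of wavelength $h$?\smallskip

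\textbf{B.} For which $\gamma$ does (\ref{L}) make $\mathcal{F}_h([0,\gamma])$ uniformly observable?\smallskip

\textbf{C.} Can filtering be replaced by reconstruction from a coarser grid?\smallskip

\textbf{D.} Is it necessary to observe every ray?

\subsection{Wigner measures and aliased rays}

Our tool is the Wigner measure of a sequence of discrete functions, introduced by Maci\`a \cite{Ma}. It has been applied to numerical waves with periodic boundary conditions \cite{Ma2} and on non-uniform one-dimensional grids \cite{MZ}. For reflection in the continuous setting, see G\'erard and Leichtnam \cite{GL}.

A \textbf{quasimode} is a sequence $u=u_h\in\ell^2(\Omega_h)$, $h\to0$, with numbers $E_h>0$ such that
\begin{equation}
\|u\|=1,\qquad\|(P_h-E_h)u\|=o(h\sqrt{E_h}).\label{quasi}
\end{equation}
Suppose $E_h\to E\in(0,4)$ and let $Q:=(-\pi,\pi)^2$. The curve $\Sigma:=\{\xi\in Q:p(\xi)=E\}$ is closed, symmetric and strictly convex.\footnote{It is star-shaped because $\xi\cdot\nabla p>0$. With $c_i=\cos\xi_i$, its curvature is a positive multiple of $(c_1+c_2)(1-c_1c_2)>0$.} A Wigner measure $\mu$ of $(u_h)$ at scale $h$ is a probability measure on $\overline\Omega\times\Sigma$, and $\nabla p\cdot\nabla_x\mu=0$ away from $\partial\Omega$. We define the \textbf{reflection set} $K\subset\partial\Omega$ as the projection of the support of the distribution $\nabla p\cdot\nabla_x\mu$. The \textbf{active frequencies} at $x\in\partial\Omega$ form the closed set
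\[
A(x):=\{\xi\in\Sigma:(x,\xi)\in\supp\mu\}.
\]

A frequency $\xi\in\Sigma$ is \textbf{outgoing}, \textbf{incoming} or \textbf{glancing} at $x$ when $\nu\cdot\nabla p(\xi)$ is positive, negative or zero. The two ends of a chord of $\Sigma$ parallel to $\nu$ form a \textbf{specular pair}. A smooth mirror couples only such pairs. On a grid, frequencies are defined modulo $2\pi\Z^2$, and a line parallel to $\nu$ crosses many translates of $\Sigma$. Its transversal crossings, reduced modulo $2\pi\Z^2$, are the \textbf{channels} of the line. The staircase couples all of them.\footnote{This Bragg diffraction has been observed numerically in tight-binding models \cite{MBH}.} They are finite in number if $\nu$ is rational. Otherwise they are equidistributed in $\Sigma$ with respect to
\[
|A|_\nu:=\int_A|d(\tau\cdot\xi)|,\qquad\tau\perp\nu,\quad|\tau|=1 .
\]

This coupling is a form of the aliasing studied in \cite{Ma}. There, the Wigner measure of a sampled sequence is computed when the aliased pieces are mutually singular, and an example shows that interference spoils the formula otherwise. An observability estimate concerns all solutions, so we cannot make such a hypothesis. We need a law that survives arbitrary interference.

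\subsection{The majority rule and its consequences}

\begin{definition}
A closed set $A\subset\Sigma$ is a \textbf{majority} for $\nu$ if $|A|_\nu\geq\frac12|\Sigma|_\nu$, or if $\nu$ is rational and some line parallel to $\nu$ has more than half of its channels in $A$.
\end{definition}

Our answer to \textbf{A} is the following.

\begin{theorem}\label{Tmaj}
Let $\mu$ be a Wigner measure of a quasimode with $E_h\to E\in(0,4)$. Then $K\neq\emptyset$, and $A(x)$ is a majority for $\nu(x)$ at all points $x$ of a dense subset of $K$. This subset contains every point of $K$ that does not lie on a straight segment of $\partial\Omega$.
\end{theorem}

The number of channels required cannot be raised (Remark \ref{Rsharp}). The rule is strong enough to settle \textbf{B}.

\begin{theorem}\label{Tobs}
Assume (\ref{L}) and let $\omega=\emptyset$. Then $\mathcal{F}_h([0,\gamma])$ is uniformly observable if and only if $\gamma<4$.
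\end{theorem}

Concerning \textbf{C}, let $\psi(x):=(1-|x_1|)_+(1-|x_2|)_+$. An element of $\ell^2(\Omega_h)$ is a \textbf{two-grid function} of ratio $1/N$ if it has the form $n\mapsto\sum_{l\in\Z^2}U_l\,\psi(n/N-l)$. These are the samples of the piecewise bilinear reconstructions of \cite{Ma} on the grid of step $Nh$.

\begin{corollary}\label{Ctwo}
Assume (\ref{L}), let $\omega=\emptyset$, and let $N\geq3$ be an integer. The solutions whose initial position and velocity are two-grid functions of ratio $1/N$ are uniformly observable.
\end{corollary}

Finally, the answer to \textbf{D} is negative.

\begin{theorem}\label{Tconv}
Let $\Omega$ be strictly convex.\smallskip

i) For $\mu$ as in Theorem \ref{Tmaj}, either $\supp\mu$ has positive Lebesgue measure in $\Omega\times\Sigma$, or it lies over finitely many chords of $\Omega$ with rational endpoints.\smallskip

ii) For every compact $I\subset(0,4)$ there is an open set $\omega$, with $\overline\omega\subset\Omega$, such that $\mathcal{F}_h(I)$ is uniformly observable with $\cO=\emptyset$.
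\end{theorem}

The analogous statements for the continuous Laplacian are false, as the whispering gallery modes of the disc show. In the disc, the set $\omega$ of ii) misses an open set of billiard trajectories.

Our results are limited to the plane, and the time $T$ is not explicit. We do not obtain a geometric condition that is both necessary and sufficient for (\ref{obs}).

\subsection{Strategy of proof: correlations along the staircase}

Extended by zero, a quasimode solves a Helmholtz equation on $\Z^2$ with source $\partial_hu$. We associate two distributions in $\xi$ with almost every point of the boundary. The first, $J$, is the Wigner measure of the source. The second, $X$, is the correlation between the source and the solution. They satisfy $(p-E)X=-J\leq0$, and $\im X$ describes the reflection.

The solution and the source lie on opposite sides of the boundary. As in the Wiener--Hopf method, $X$ is therefore holomorphic in a half-plane along each line parallel to $\nu$. It extends meromorphically, with poles only at active channels. Since $J\geq0$, it \emph{vanishes} at the inactive ones. The majority rule follows by comparing the numbers of zeros and poles, as in the density theorems of sampling theory.

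Theorem \ref{Tobs} is then obtained by maximizing a norm over $K$. The right norm is the one whose unit circle is $\Sigma$ turned through a right angle.

\subsection{Plan of the article}

Section \ref{Sbound} contains the estimates on boundary values. The distributions $X$ and $J$ are constructed in Section \ref{Scorr}. Theorem \ref{Tmaj} is proved in Section \ref{Ssame}, and longer wavelengths are considered in Section \ref{Slong}. The observability results are derived in Section \ref{Sobs}. Two technical statements are proved in Section \ref{Stools}.

\section{Notations and conventions}

We write $\la y\ra:=(1+|y|^2)^{1/2}$. Scalar products are linear in the first argument, and subsequences are extracted without comment. A function $\chi$ on $\R^2$ acts on discrete functions as multiplication by $\chi(hn)$. We set $\mathsf{T}_iu(n):=u(n+e_i)$, $\nabla_i:=\mathsf{T}_i-1$ and $\|\nabla u\|^2:=\la Pu,u\ra$. Poincar\'e's inequality reads $h\|u\|\leq C\|\nabla u\|$ on $\ell^2(\Omega_h)$.

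The signed distance to $\partial\Omega$, positive in $\Omega$, is denoted by $\sd$. It is $C^1$ near the boundary, and
\begin{equation}
|\sd(x')-(x'-x)\cdot\nu(x)|\leq C|x'-x|^2,\qquad x\in\partial\Omega,\ x'\in\R^2.\label{dist}
\end{equation}
By (\ref{FT}), near a rational point the boundary is a graph over its tangent line, and this graph is constant or strictly monotone on each side of the point.

A quasimode will be in one of two \textbf{regimes}, with wavelength $\e:=h/\sigma$:
\[
\begin{array}{llll}
h\sim\e: & E_h\to E\in(0,4), & \sigma:=1, & q:=p-E;\\[2pt]
h\ll\e: & E_h\to0,\ \ E_h/h^2\to\infty, & \sigma:=\sqrt{E_h}, & q:=|\xi|^2-1 .
\end{array}
\]
The remaining case $E_h=O(h^2)$ is treated separately. In both regimes $\e\to0$, and $q_h(\xi):=\sigma^{-2}(p(\sigma\xi)-E_h)$ converges to $q$ locally, with all its derivatives. We put $\Sigma:=\{q=0\}\cap Q$.

For $b\in\mathcal{S}(\R^2)$ we define
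\[
b(\e D)V(n):=\sigma^2\sum_{m\in\Z^2}\check b(\sigma m)V(n-m),\qquad\check b(y):=\int b(\xi)e^{iy\cdot\xi}\frac{d\xi}{(2\pi)^2}.
\]
This is the Fourier multiplier whose symbol is the periodization of $b(\cdot/\sigma)$. With $q_h(\e D):=\sigma^{-2}(P-E_h)$ we have $q_h(\e D)b(\e D)=(q_hb)(\e D)$. The \textbf{Wigner measure} of \cite{Ma}, restricted to $\R^2\times Q$, is the positive measure such that, along a subsequence,
\[
\la\chi\,b(\e D)u,u\ra\to\int\chi(x)b(\xi)\,d\mu,\qquad\chi\in C_c^\infty(\R^2),\ b\in C_c^\infty(Q).
\]

Given a unit vector $\nu$, we write $\xi=k\tau+\lambda\nu$. The function $q(k,\cdot)$ has exactly two zeros on each chord of $\Sigma$, which merge into a double zero at the two glancing points. By the Weierstrass preparation theorem and compactness, there is a neighborhood $\mathcal{N}\subset Q$ of the convex hull of $\Sigma$ on which
\begin{equation}
q_h=\tilde q\,\big((\lambda-\alpha(k))^2+\beta(k)\big)=\tilde q\,(\lambda-\lambda_-)(\lambda-\lambda_+),\qquad\lambda_\pm:=\alpha\pm\sqrt{-\beta}.\label{weier}
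\end{equation}
Here $\tilde q>0$, the functions $\alpha,\beta$ are real, and all derivatives of $\tilde q^{\pm1},\alpha,\beta$ are bounded uniformly in $\nu$ and in small $h$. We use the same letters for the factorization of $q$.

\section{\label{Sbound}Boundedness properties}

\subsection{The normal derivative}

We start with a version of Rellich's inequality for the staircase.

\begin{lemma}\label{Lhid}
For $h$ small, every $E\in\R$ and every $u\in\ell^2(\Omega_h)$,
\[
\|\partial_hu\|^2\leq C\mathcal{R},\qquad\mathcal{R}:=h\|\nabla u\|^2+\|(P_h-E)u\|\,\|\nabla u\|.
\]
\end{lemma}

\begin{proof}
Let $g:=\partial_hu$. For real $\varphi\in C_c^\infty(\R^2)$, the operator $B_\varphi:=\varphi\mathsf{T}_i-\mathsf{T}_i^{-1}\varphi$ is skew-adjoint, and $\|B_\varphi u\|\leq C\|\varphi\|_{C^1}\|\nabla u\|$. Moreover $[\nabla_j,B_\varphi]=B_{\varphi(\cdot+he_j)-\varphi}\mathsf{T}_j$. Hence
\[
\re\la Pu,B_\varphi u\ra=\sum_j\re\la\nabla_ju,[\nabla_j,B_\varphi]u\ra=O(h\|\nabla u\|^2),
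\]
and so $\re\la g,B_\varphi u\ra=O(\mathcal{R})$. The value of $u$ next to an exterior node is a difference of $u$, up to sign. Taking $\varphi=\chi^2$ and $d_i:=\mathsf{T}_i-\mathsf{T}_i^{-1}$, we therefore get
\begin{equation}
\re\la\chi^2g,d_iu\ra=O(\mathcal{R}),\qquad i=1,2.\label{rel}
\end{equation}

It suffices to bound $\|\chi g\|^2$ for $\chi$ supported near a given boundary point. If $\nu_1\nu_2\neq0$ there, then $g=\sum_i\mathrm{sign}(\nu_i)d_iu$ at the nearby exterior nodes, and (\ref{rel}) gives the result.

Otherwise we may assume that $\nu=e_2$ at that point, and that $\Omega$ lies locally above a graph of slope less than $1/2$ in modulus. Let $(j,H(j))$ be the lowest interior node of column $j$, and let $a_j$ be the value of $u$ there. The jumps of $H$ are $\pm1$, and two consecutive jumps have opposite signs. The graph changes monotonicity at most once, so there are never three consecutive jumps. The function $g$ is carried by the nodes $(j,H(j)-1)$, where
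\[
d_2u=a_j,\qquad g=a_j+\sum_{j'=j\pm1,\ H(j')<H(j)}a_{j'}.
\]
Let $\tilde a_j:=\chi a_j$. Up to $O(\mathcal{R})$, the left side of (\ref{rel}) for $i=2$ equals
\[
\sum_j|\tilde a_j|^2+\re\sum_{H(j)\neq H(j+1)}\tilde a_j\overline{\tilde a_{j+1}}\ \geq\ (1-2^{-1/2})\sum_j|\tilde a_j|^2 .
\]
The inequality holds because the adjacency matrix of a path with at most three vertices has norm at most $\sqrt2$. Finally, $\|\chi g\|^2\leq C\sum|\tilde a_j|^2+O(\mathcal{R})$.
\end{proof}

\subsection{The boundary layer}

Let $u$ be a quasimode in either regime. Then $\|\nabla u\|\leq C\sigma$, and Lemma \ref{Lhid} gives $\|\partial_hu\|^2\leq Ch\sigma^2$. Setting $U:=\e^{-1/2}u$ and $W:=\e^{-1/2}\sigma^{-2}\partial_hu$, we obtain
\begin{equation}
q_h(\e D)U=F-W,\qquad\|F\|=o(\sqrt\e),\qquad\|W\|^2\leq C/\sigma.\label{eqU}
\end{equation}

The support of $W$ is the union of a bounded number of sets, each meeting every row at most once or every column at most once. On $\Z$ one has $\sup|V|^2\leq\sigma\|V\|^2+\sigma^{-1}\|\nabla V\|^2$. By duality, $\|(1+\sigma^{-2}P)^{-1/2}W\|\leq C$. Dividing (\ref{eqU}) by $q_h$, we find
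\begin{equation}
\|(1-\theta(\e D))U\|\leq C\qquad\text{if }\theta\in C_c^\infty(Q)\text{ equals }1\text{ near }\Sigma.\label{ell}
\end{equation}
In particular, $\mu$ is a probability measure on $\overline\Omega\times\Sigma$.

Although $\|U\|=\e^{-1/2}$, the part of $U$ within a few wavelengths of the boundary is bounded, glancing frequencies included.

\begin{proposition}\label{Player}
Let $\ell(S)$ be the $\ell^2$ norm of $U$ on $\{|\sd(hn)|\leq S\e\}$. Then $\ell(S)\leq CS^{12}$ for all $S\geq1$.
\end{proposition}

The proof is given in paragraph \ref{sslayer}.

\section{\label{Scorr}Wigner measures at the boundary}

\subsection{The transport equation}

For $V\in\{U,W\}$, consider the complex measure on $\R^2_x\times\R^2_y$
\[
\cC_h[V]:=\sigma^2\sum_{n,m}V(n-m)\overline{W(n)}\,\delta_{(hn,\sigma m)} .
\]
It satisfies $\int\chi(x)\check b(y)\,d\cC_h[V]=\la\chi\,b(\e D)V,W\ra$. A disc of radius $\e$ contains $O(\sigma^{-2})$ points of $h\Z^2$, of which $O(\sigma^{-1})$ come from $\supp W$. By Schur's test, the total variation of $\cC_h[V]$ on $\R^2\times B(y,1)$ is at most
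\begin{equation}
C\sigma\|W\|^2\leq C\quad(V=W),\qquad C\sqrt\sigma\,\|W\|\,\ell(|y|+2)\leq C\la y\ra^{12}\quad(V=U).\label{mass}
\end{equation}
Hence $\cC_h[V]$ converges to a measure $\cC[V]$ on $\partial\Omega\times\R^2$. Let $\fm$ be the $x$-marginal of the finite measure $\la y\ra^{-15}(|\cC[U]|+|\cC[W]|)$. Disintegrate $\cC[V]=\int\delta_x\otimes\cC_x[V]\,d\fm(x)$, and define tempered distributions in $\xi$ by
\[
\la X_x,b\ra:=\int\check b\,d\cC_x[U],\qquad\la J_x,b\ra:=\int\check b\,d\cC_x[W],\qquad\Phi_x:=-2\im X_x .
\]
We call $\Phi_x$ the \textbf{flux} at $x$. When $h\sim\e$, all three are $2\pi\Z^2$-periodic. The proof of (\ref{mass}) also shows that
\begin{equation}
\|\partial_hu\|^2_{\cO}=o(hE_h)\quad\Longrightarrow\quad\fm(\cO)=0.\label{mO}
\end{equation}

\begin{proposition}\label{Ptrans}
We have
\begin{equation}
\nabla q\cdot\nabla_x\mu=\Phi_x(\xi)\,\fm(dx)\qquad\text{in }\mathcal{D}'(\R^2\times Q).\label{trans}
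\end{equation}
Moreover, for $\fm$-almost every $x$, with $\nu=\nu(x)$:\smallskip

i) $J_x\geq0$ and $qX_x=-J_x$.\smallskip

ii) $\cC_x[U]$ is carried by $\{y\cdot\nu\leq0\}$ and $\cC_x[W]$ by $\{|y\cdot\nu|\leq\rho\}$. Here $\rho:=\max_i|\nu_i|$ if $h\sim\e$, and $\rho:=0$ if $h\ll\e$.
\end{proposition}

\begin{proof}
Take $\chi,b$ real and $M:=\chi\,b(\e D)$. By Taylor's formula,
\[
\tfrac{i}{\e}[q_h(\e D),M]=\nabla\chi\cdot(b\nabla q_h)(\e D)+O(\e).
\]
On the other hand, (\ref{eqU}) and $\|F\|\|U\|\to0$ give
\[
\tfrac{i}{\e}\la[q_h(\e D),M]u,u\ra=-i\la MU,W\ra+i\overline{\la M^*U,W\ra}+o(1).
\]
By (\ref{mass}), exchanging $\chi$ and $b(\e D)$ in these pairings costs $O(\e)$. Thus $\int b\,\nabla q\cdot\nabla\chi\,d\mu=2\im\int\chi\la X_x,b\ra\,d\fm$, which is (\ref{trans}).

If $b\geq0$, then $\la b(\e D)\chi W,\chi W\ra\geq0$, whence $J_x\geq0$. Applying $M$ to (\ref{eqU}) and pairing with $W$ gives $qX_x=-J_x$. The term in $F$ disappears because $\|M^*W\|\leq C$, again by Schur's test.

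If $W(n)\neq0$, then $hn$ is outside $\Omega$ and has a neighbor inside. So $-h\max_i|\nu_i|-o(h)\leq\sd(hn)\leq0$, with $\nu$ taken at the nearest boundary point. If $U(n-m)\neq0$, then $\sd(hn-\e y)>0$ for $y=\sigma m$. Statement ii) now follows from (\ref{dist}).
\end{proof}

\subsection{Computation of the flux}

Fix $x$ as in Proposition \ref{Ptrans} and drop it from the notation. We write $f[a,b]$ for the divided difference of $f$, with $f[a,a]:=f'(a)$.

\begin{proposition}\label{Pflux}
There is a finite positive measure $\varpi$ on $\R$ such that $J=J_k(\lambda)\,d\lambda\,\varpi(dk)$, with the following properties.\smallskip

i) For $\varpi$-almost every $k$, $J_k$ is a nonzero entire function, nonnegative on $\R$ and bounded by a polynomial times $e^{\rho|\im\lambda|}$. The poles of $R_k:=J_k/q(k,\cdot)$ are real.\smallskip

ii) For $b\in C_c^\infty(Q)$,
\begin{equation}
\la\Phi,b\ra=2\pi\int_{\tau\cdot\Sigma}\big(bJ_k/\tilde q\big)[\lambda_-(k),\lambda_+(k)]\,\varpi(dk).\label{flux}
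\end{equation}

iii) $|\la\Phi,b\ra|\leq C\|b\|_{C^1}$, with $C$ independent of $x$.
\end{proposition}

\begin{proof}
We have $|\la J,b\ra|\leq\sup\la y\ra^{15}|\check b|$, so the $J$-measure of unit discs is uniformly bounded. Let $\varpi$ be the $k$-marginal of $\la\xi\ra^{-3}J$. Disintegration gives measures $J_k$ with $\int\la\xi\ra^{-3}dJ_k=1$. Testing against a countable family of functions of $\lambda$ shows that almost every $J_k$ has spectrum in $[-\rho,\rho]$. The Paley--Wiener--Schwartz theorem gives the first assertion. Moreover, $J_k$ is reproduced by convolution with a fixed band-limited Schwartz function. Hence $J_k(\lambda)$ is locally bounded on $\R\times\mathbb{C}$, uniformly in $x$. Thus iii) follows from ii).

By Proposition \ref{Ptrans}, $X$ is the boundary value of a holomorphic function $\lambda\mapsto X(\cdot,\lambda)\in\mathcal{S}'(\R_k)$ on $\{\im\lambda<0\}$. By uniqueness of boundary values,
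\begin{equation}
q(k,\lambda)X(k,\lambda)=-J_k(\lambda)\,\varpi(dk),\qquad\im\lambda<0.\label{holo}
\end{equation}
Take a circle in the lower half-plane on which $q(k,\cdot)$ does not vanish for $k$ in some interval. Cauchy's theorem for $X$ gives $\oint\lambda^jR_k\,d\lambda=0$ for all $j\geq0$ and almost every $k$ in that interval. Countably many such choices exclude poles in the lower half-plane. Conjugation excludes them in the upper one.

Since $q\Phi=0$, the number $\la\Phi,b\ra$ depends only on $b|_\Sigma$. Near $\Sigma$ we can write $b=b_0(k)+b_1(k)\lambda$ modulo a smooth multiple of $q$; at the glancing points this is Malgrange's division theorem. After a partition of unity in $k$, choose a fixed contour, symmetric about $\R$, that encloses $\lambda_\pm(k)$ and no other zero of $q$. The distribution $2i\im X$ is the jump across $\R$ between $X(\cdot,\lambda)$ and $\overline{X(\cdot,\bar\lambda)}$. Both equal $-R_k\varpi$ near the contour. Therefore
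\[
\la\Phi,b\ra=\frac1i\int\oint(b_0+b_1\lambda)R_k\,d\lambda\,\varpi(dk).
\]
If $\lambda_\pm$ are not real, the inner integral vanishes by i). Otherwise its residues add up to the divided difference in (\ref{flux}).
\end{proof}

Away from the glancing points, (\ref{flux}) says that $\Phi$ is the measure
\begin{equation}
\Phi=2\pi\sum_\pm\frac{J_k(\lambda_\pm)}{\partial_\lambda q(k,\lambda_\pm)}\,\delta_{\lambda_\pm}(d\lambda)\,\varpi(dk).\label{fluxm}
\end{equation}

\section{\label{Ssame}High frequency analysis: $h\sim\e$}

In this section $\sigma=1$ and $q=p-E$. The set $K$ is compact. It is not empty, since a nonzero measure with bounded support cannot be invariant under the free flow.

\subsection{Rays and channels}

For $x\in\partial\Omega$ and $\xi\in\Sigma$ not glancing, let $w(x,\xi)$ be the one of the vectors $\pm\nabla p(\xi)$ that points into $\Omega$.

\begin{lemma}\label{Lray}
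Let $\xi\in A(x)$ be non-glancing and $w:=w(x,\xi)$. There is $t_1>0$ such that $x+t_1w\in K$ and $(x+tw,\xi)\in\supp\mu$ for $0\leq t\leq t_1$.
\end{lemma}

\begin{proof}
If $\mu$ were carried by $\partial\Omega\times Q$ near $(x,\xi)$, testing (\ref{trans}) against $\sd\,\chi\,b$ would give $\int\chi b\;\nu\cdot\nabla p\,d\mu=0$, and $\mu$ would vanish there. Hence $(x,\xi)$ is a limit of points of $\supp\mu$ lying over $\Omega$. The flow preserves $\supp\mu$ over the complement of $K$. By transversality and closedness, $(x+tw,\xi)\in\supp\mu$ for small $t>0$. The ray stays in $\supp\mu$ until it meets $K$, and it must meet $K$ because $\Omega$ is bounded.
\end{proof}

We shall count channels as follows. Let $A\subset\Sigma$ be a finite union of arcs. If $\nu$ is irrational, Weyl's equidistribution theorem shows that each line has
\begin{equation}
\frac{t\,|A|_\nu}{2\pi^2}+o(t)\quad\text{channels in }A\text{ with }|\lambda|\leq t.\label{countirr}
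\end{equation}
If $\nu=m/|m|$ with $m\in\Z^2$ primitive, the channels of the line $k$ are the non-glancing $\xi\in\Sigma$ with $\tau\cdot\xi\in k+(2\pi/|m|)\Z$. So each line has
\begin{equation}
\frac{|m|\,|A|_\nu}{2\pi}+O(1)\quad\text{channels in }A,\label{countrat}
\end{equation}
where the error depends only on the number of arcs.

By (\ref{trans}), $\supp\Phi_x\cap Q\subset A(x)$ for $\fm$-almost every $x$. By (\ref{fluxm}) and periodicity, almost every $J_k$ then vanishes at the channels outside $A(x)$. These zeros are at least double, since $J_k\geq0$. Consequently,
\begin{equation}
R_k\text{ vanishes at every inactive channel, for }\varpi\text{-almost every }k.\label{zero}
\end{equation}

The main step towards Theorem \ref{Tmaj} is the next statement. Its proof occupies the two following paragraphs.

\begin{proposition}\label{Pmaj}
For $\fm$-almost every $x$, either $\Phi_x=0$ or $A(x)$ is a majority for $\nu(x)$.
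\end{proposition}

\subsection{Irrational points}

Suppose that $\nu$ is irrational and $|A(x)|_\nu<\frac12|\Sigma|_\nu$. Enlarge $A(x)$ to a finite union of arcs $A$ with the same property. If $\varpi\neq0$, pick $k$ satisfying (\ref{zero}) and Proposition \ref{Pflux}.i).

Let $n_J(t)$ and $n_q(t)$ count the zeros of $J_k$ and $q(k,\cdot)$ in the disc $|\lambda|\leq t$. The function $q(k,\cdot)$ is an exponential sum with real frequencies. The extreme ones are $\pm\rho$, and their coefficients are nonzero because $|\nu_1|\neq|\nu_2|$. Such a sum has $n_q(t)=2\rho t/\pi+O(1)$; see \cite{La}.

The line passes through each glancing point of the torus at most once. Apart from these, the poles of $R_k$ are simple and lie at channels in $A$. By (\ref{zero}) and (\ref{countirr}),
\[
n_J(t)\geq n_q(t)+\frac{t}{2\pi^2}\big(|\Sigma|_\nu-2|A|_\nu\big)+o(t).
\]
But Jensen's formula and the growth of $J_k$ give $\int_1^rn_J(t)\,dt/t\leq2\rho r/\pi+O(\log r)$. This is a contradiction. Hence $\varpi=0$ and $\Phi_x=0$.

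\subsection{Rational points}

There are countably many rational vectors, so we may fix $\nu=m/|m|$ with $m$ primitive and consider the points where $\nu(x)=\nu$. Put $m':=|m|\tau\in\Z^2$. We assume that $A(x)$ is not a majority and prove that $\Phi_x=0$, discarding $\fm$-null sets as we go.\medskip

\textbf{Step 1: there are no poles at glancing points.} Let $\xi^g\in\Sigma$ be glancing for $\nu$, and set $k^g:=\tau\cdot\xi^g$. Take $\zeta\in C_c^\infty(\R^2)$ equal to $1$ near $0$, and
\[
b_r(\xi):=\nu\cdot(\xi-\xi^g)\,\zeta\big((\xi-\xi^g)/r\big).
\]
As $r\to0$, these functions are bounded in $C^1$ and tend to zero uniformly. By (\ref{trans}), $\int\chi\la\Phi_{x'},b_r\ra\,d\fm(x')\to0$ for every $\chi$.

If $\nu(x')\neq\pm\nu$, then $\Phi_{x'}$ is a measure near $\xi^g$, so $\la\Phi_{x'},b_r\ra\to0$. If $\nu(x')=\pm\nu$, then (\ref{flux}) shows that $\la\Phi_{x'},b_r\ra$ converges. For $\nu(x')=\nu$ its limit is $2\pi\varpi(\{k^g\})(J_{k^g}/\tilde q)(\xi^g)$. By Proposition \ref{Pflux}.iii) and dominated convergence, the limit vanishes $\fm$-almost everywhere.

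Thus almost every $J_k$ vanishes, necessarily to second order, at the real double zeros of $q(k,\cdot)$. The poles of $R_k$ are therefore simple and lie at active channels.\medskip

\textbf{Step 2: the source has a spectral gap.} By periodicity, $J_k$ is a Laurent polynomial in $z:=e^{i\lambda/|m|}$, with exponents at most $d:=\max_i|m_i|$ in modulus. On a line that meets $\Sigma+2\pi\Z^2$, the function $q(k,\cdot)$ contains both $z^d$ and $z^{-d}$. Indeed, these terms can cancel only if $|m_1|=|m_2|=1$, and then $q(k,\cdot)$ is the constant $4-E$.

On such a line, $R_k$ is a nonzero rational function of $z$, finite at $0$ and $\infty$. It has as many zeros as poles on the Riemann sphere. Let $e(k)$ be the number of active channels minus the number of inactive ones. By (\ref{zero}) and Step 1, for $\varpi$-almost every such line,
\begin{equation}
e(k)\geq0,\qquad\text{and}\qquad e(k)\geq2\ \text{ if $R_k$ vanishes at $z=0$ and $z=\infty$}.\label{excess}
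\end{equation}

The integral of $e(k)$ over a period equals $2|A(x)|_\nu-|\Sigma|_\nu<0$. So $e<0$ on some line that contains no glancing point. As $A(x)$ is closed, $e<0$ on the neighboring lines too, and $\varpi$ does not charge them. Hence there is a smooth $2\pi$-periodic function $\phi\not\equiv0$ with
\begin{equation}
\phi(m'\cdot\xi)\,J_x=0.\label{gap}
\end{equation}

\textbf{Step 3: the steps of the staircase carry no correlation.} We claim that
\begin{equation}
\cC_x[U](\{jm'\})=0\qquad\text{for all }j\in\Z.\label{modes}
\end{equation}
Call a set $n+\Z m'$ a \textbf{row}. The product $U(n-jm')\overline{W(n)}$ vanishes unless $n\notin\Omega_h$ and $n-jm'\in\Omega_h$. This proves (\ref{modes}) for $j=0$. It also proves it almost everywhere on the interior of a segment of $\partial\Omega$. By (\ref{FT}) only finitely many points remain, so we may assume $\fm(\{x\})>0$.

Let $0\leq\chi_r\leq1$ be smooth, equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$. Put $W_r:=\chi_rW$, and let $\phi(D)$ be the convolution along rows with symbol $\phi(m'\cdot\xi)$. Expanding $|\phi|^2$ in Fourier series and using (\ref{gap}), we find
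\begin{equation}
\lim_{h\to0}\|\phi(D)W_r\|^2=\int\chi_r^2(x')\int_{[-\pi,\pi)^2}|\phi(m'\cdot\xi)|^2\,dJ_{x'}\,d\fm(x')\longrightarrow0\quad\text{as }r\to0.\label{small}
\end{equation}

Fix $j\neq0$ and $\delta>0$, and let $L$ be given by Lemma \ref{Lriesz}. In a small box centered at $x$, the boundary is a graph which is monotone on each side of $x$. Each row therefore enters or leaves $\Omega_h$ at most twice in this box. Consider the nodes $n\notin\Omega_h$ with $hn\in B(x,r)$ and $n-jm'\in\Omega_h$. There are at most $4|j|$ of them in each row. For each one, let $\mathcal{I}$ be the maximal run of consecutive nodes of the row that lies in $\Omega_h$ and contains $n-jm'$.

Suppose that $\mathcal{I}$ has at least $L$ nodes. Since $W$ vanishes on $\mathcal{I}$, Lemma \ref{Lriesz} applies to $W_r$ on that row. Summing over the nodes $n$ of this kind gives
\[
\sum|W(n)|^2\leq4|j|\big(\delta\|W\|^2+L\|\phi(D)W_r\|^2\big).
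\]
The corresponding values $U(n-jm')$ are bounded in $\ell^2$ by Proposition \ref{Player}.

Suppose now that $\mathcal{I}$ has fewer than $L$ nodes. Then the graph has its minimum at $x$, the set $h\mathcal{I}$ is within $O(Lh)$ of $x$, and its height above $x$ is $O(L^2h^2)$. For small $h$, the box contains no other interior node in this row and none in lower rows. In particular, there is only one such run.

Let $e\in\{\pm e_1,\pm e_2\}$ maximize $\nu\cdot e$. On the row of $\mathcal{I}-e$, the function $W_r$ is a translate of $U\mathbf{1}_{\mathcal{I}}$, or the sum of two consecutive translates if $|m_1|=|m_2|$. Convolution by a nonzero kernel is injective on finitely supported sequences. Since the dimension is at most $L$, we get $\|U\mathbf{1}_{\mathcal{I}}\|\leq C_L\|\phi(D)W_r\|$.

Together, the two cases yield
\[
\sum_{hn\in B(x,r)}|U(n-jm')W(n)|\leq C_j\sqrt\delta+C_{j,\delta}\|\phi(D)W_r\|.
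\]
Let $h\to0$, then $r\to0$, then $\delta\to0$. By (\ref{small}), we obtain (\ref{modes}).\medskip

\textbf{Step 4: conclusion.} By (\ref{modes}), $\cC_x[U]$ is carried by $\{y\cdot\nu\leq-1/|m|\}$. Hence $X(\cdot,\lambda)\to0$ as $\im\lambda\to-\infty$. By (\ref{holo}) and conjugation, $R_k$ vanishes at $z=\infty$ and $z=0$ for almost every line meeting $\Sigma$. By (\ref{excess}), such a line would have more than half of its channels in $A(x)$. So $\varpi$ does not charge these lines, and $\Phi_x=0$ by (\ref{flux}). Proposition \ref{Pmaj} is proved.\qed

\begin{remark}\label{Rsharp}
The count is optimal. Take a rational line with $2l$ channels, on which the zeros of $q$ are simple. Choose any $l+1$ of the channels, and add the $d-l$ exponential solutions that decay in $\{n\cdot m>0\}$. The Dirichlet condition on this half-plane is a Vandermonde system of $d$ equations for these $d+1$ amplitudes. It has a solution with no zero entry, which uses exactly the chosen channels.
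\end{remark}

\subsection{Proof of Theorems \ref{Tmaj} and \ref{Tconv}.i)}

Let $K'$ be the set of $x\in K$ at which $A(x)$ is a majority. By (\ref{trans}) and Proposition \ref{Pmaj}, $K'$ is dense in $K$.

\begin{lemma}\label{Lclos}
Let $x_j\in K'$ converge to $x$, and suppose $|A(x)|_{\nu(x)}<\frac12|\Sigma|_{\nu(x)}$. Then, for large $j$, $\nu(x_j)=\nu(x)$ is rational and some line has more than half of its channels in $A(x_j)$.
\end{lemma}

\begin{proof}
Choose a finite union of arcs $A$ that is a neighborhood of $A(x)$ and satisfies $|A|_\nu\leq(\frac12-c)|\Sigma|_\nu$ for $\nu$ near $\nu(x)$, with $c>0$. Since $\supp\mu$ is closed, $A(x_j)\subset A$ for large $j$. So $\nu(x_j)=m_j/|m_j|$ is rational, and some line has more than half of its channels in $A(x_j)$. By (\ref{countrat}), the $m_j$ are bounded. The convergent sequence $\nu(x_j)$ is thus eventually constant.
\end{proof}

If $x\in K$ is not on a segment of $\partial\Omega$, (\ref{FT}) forces $x_j=x$ for large $j$ in Lemma \ref{Lclos}. Hence $x\in K'$, which completes the proof of Theorem \ref{Tmaj}.

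Now let $\Omega$ be strictly convex, so that $K'=K$ and $\nu$ is injective. If $K$ is finite, then $A(x)$ is finite by Lemma \ref{Lray}, so the points of $K$ are rational. As $\supp\mu$ is invariant away from $K$, it lies over the chords joining them.

If $K$ has an accumulation point $x$, Lemma \ref{Lclos} gives $|A(x)|_\nu\geq\frac12|\Sigma|_\nu$. By Lemma \ref{Lray}, $K$ is seen from $x$ in a set of directions of positive measure, so it has positive length. All but countably many points $x'\in K$ are irrational, and at these $A(x')$ has positive measure. The rays provided by Lemma \ref{Lray} then fill a subset of $\supp\mu$ of positive measure. This proves Theorem \ref{Tconv}.i).

\subsection{Lions' condition}

\begin{proposition}\label{Plions}
For every $x_0\in\R^2$, the set $K$ contains a point where $(x-x_0)\cdot\nu(x)\leq0$.
\end{proposition}

\begin{proof}
Take $x_0=0$ and suppose $x\cdot\nu>0$ on $K$. Let $x^\perp$ be the rotation of $x$ by $\pi/2$, let $G$ be the norm with unit circle $\Sigma$, and put $\Psi(x):=G(x^\perp)$.\footnote{The use of a rotated norm to reverse orthogonality is classical in Minkowski geometry; see \cite{MS}.} We claim that
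\begin{equation}
\nabla\Psi(x)\cdot\nabla p(\xi)\text{ has the sign of }x\cdot\xi,\qquad x\neq0,\ \xi\in\Sigma.\label{sign}
\end{equation}
Let $\eta\in\Sigma$ be a positive multiple of $x^\perp$. The two quantities are positive multiples of $\det(\nabla p(\xi),\nabla p(\eta))$ and $\det(\xi,\eta)$. These have the same sign, because the Gauss map of $\Sigma$ is an odd, orientation-preserving homeomorphism.

Let $x$ maximize $\Psi$ on $K$, and let $\xi\in A(x)$ be non-glancing. By Lemma \ref{Lray} and the strict convexity of the level curves of $\Psi$, we have $\nabla\Psi(x)\cdot w(x,\xi)<0$. By (\ref{sign}),
\begin{equation}
x\cdot\xi<0\ \text{ if $\xi$ is outgoing},\qquad x\cdot\xi>0\ \text{ if $\xi$ is incoming}.\label{side}
\end{equation}
Since $x\cdot\nu>0$, the function $x\cdot\xi$ increases along each chord from its incoming end to its outgoing end. Therefore $A(x)$ contains no specular pair. It contains neither end of the chords that pass near the origin. Hence $|A(x)|_\nu<\frac12|\Sigma|_\nu$.

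Take $x_j\in K'$ tending to $x$. By Lemma \ref{Lclos}, $\nu(x_j)=\nu(x)$ and $A(x_j)$ contains a specular pair. Thus $x_j\neq x$, and by (\ref{FT}) the boundary contains the segment $[x_j,x]$. We may assume that $x-x_j$ is a positive multiple of a fixed unit vector $\tau$. As $\Psi(x_j)\leq\Psi(x)$, we have $\nabla\Psi(x)\cdot\tau>0$.

The specular pairs must collapse to a glancing point, since $A(x)$ contains none. So one of the two associated directions $w$ tends to $\tau$ after normalization. By Lemma \ref{Lray}, the ray from $x_j$ in that direction reaches a point $x_j'\in K$. It does so only after passing over $x$, so $(x_j'-x)\cdot\tau>0$.

It follows that $(x_j'-x)/|x_j'-x|\to\tau$. This is clear if $x_j'$ stays away from $x$, and if $x_j'\to x$ it holds because $\partial\Omega$ is $C^1$. By convexity, $\Psi(x_j')>\Psi(x)$ for large $j$, a contradiction.
\end{proof}

\section{\label{Slong}Longer wavelengths: $h\ll\e$ and bounded frequencies}

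A quasimode is \textbf{invisible} if $\|\partial_hu\|_{\cO}^2=o(hE_h)$ and $\|u\|_\omega\to0$.

\begin{proposition}\label{Pinv}
Under (\ref{L}), there is no invisible quasimode with $E_h\leq\gamma<4$.
\end{proposition}

\begin{proof}
If $h\sim\e$, then $K\cap\cO=\emptyset$ by (\ref{mO}) and (\ref{trans}). This contradicts Proposition \ref{Plions}.

If $h\ll\e$, then $\cC_x[W]$ is a measure carried by $\{y\cdot\nu=0\}$. So $J_k$ is a constant, and $\tilde q=1$. Test (\ref{trans}) against a function equal to $(x-x_0)\cdot\xi$ near $\overline\Omega\times\Sigma$. By (\ref{flux}),
\[
-2=-\int2|\xi|^2\,d\mu=2\pi\int(x-x_0)\cdot\nu(x)\Big(\int_{|k|\leq1}J_k\,\varpi(dk)\Big)d\fm(x).
\]
The right side is nonnegative by (\ref{mO}) and (\ref{L}), which is absurd.

It remains to consider $E_h/h^2\to s^2<\infty$. The piecewise bilinear interpolants of $h^{-1}u$ on $h\Z^2$ are bounded in $H^1(\R^2)$. They converge in $L^2$ to a function $v$ of norm one, supported in $\overline\Omega$. For $\chi\in C_c^\infty(\Omega\cup\cO)$,
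\[
h^{-1}|\la u,(P-E_h)\chi\ra|\leq Ch^{-2}\|(P_h-E_h)u\|+Ch^{-3/2}\|\partial_hu\|_{\cO}\to0 .
\]
Hence $\Delta v+s^2v=0$ in $\Omega\cup\cO$. By (\ref{L}), $\cO$ contains a disc centered on $\partial\Omega$, and $v$ vanishes on an open part of this disc. By analyticity $v=0$, a contradiction.
\end{proof}

\section{\label{Sobs}Observability of filtered and reconstructed data}

\subsection{From quasimodes to waves}

The reduction in this paragraph follows the resolvent method of Burq and Zworski \cite{BZ} and Miller \cite{Mi05}, together with the wave packet criterion of \cite{RTTT}. We include it because uniformity in $h$ matters.

Set $z=(z_+,z_-)$, with $z_\pm:=2^{-1/2}(P_h^{1/2}u\mp ihu')$. Then $\|z\|^2=\mathcal{E}(u)$, and (\ref{wave}) becomes $z'=i\cA z$. The integrand in (\ref{obs}) is $\|\cB z\|^2$, where
\[
\cA:=h^{-1}\mathrm{diag}\big(P_h^{1/2},-P_h^{1/2}\big),\qquad\cB z:=\big(h^{-1/2}\mathbf{1}_{\cO}\partial_hu,\ h\mathbf{1}_\omega u'\big).
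\]
We identify solutions with their data.

Suppose that $z$ has a single nonzero component, with $\cA$-spectrum in an interval of length one. If $E$ is the least eigenvalue of $P_h$ present in $z$, then $\|(P_h-E)u\|\leq2h\|z\|$. Lemma \ref{Lhid} gives $\|\cB z\|\leq C\|z\|$. Splitting a general $z$ into such pieces and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}
\|\cB z\|\leq C\big(\|z\|+\|(\cA-s)z\|\big),\qquad s\in\R.\label{adm}
\end{equation}

\begin{proposition}\label{Pres}
Suppose there is no invisible quasimode with $E_h\in I$. Then, for small $h$,
\begin{equation}
\|z\|^2\leq C\big(\|(\cA-s)z\|^2+\|\cB z\|^2\big)\label{res}
\end{equation}
whenever $s\in\R$ and $\mathbf{1}_{[s-1,s+1]}(\cA)z\in\mathcal{F}_h(I)$. Moreover, $\mathcal{F}_h(I)$ is uniformly observable.
\end{proposition}

\begin{proof}
We first show that, for some $\delta\in(0,1)$ and all $h\leq\delta$, we have $\|\cB z\|\geq\delta\|z\|$ for every $z\in\mathcal{F}_h(I)$ with $\cA$-spectrum in an interval of length $2\delta$. Otherwise there are counterexamples with $\delta\to0$. By Poincar\'e's inequality, the spectrum of $\cA$ avoids a fixed neighborhood of zero, so each counterexample has a single nonzero component. Normalize $\|u\|=1$, and let $E_h$ be an eigenvalue present in $u$. Then (\ref{quasi}) holds, $\|z\|^2\leq CE_h$, and $hu'=\pm i\sqrt{E_h}\,u+o(h)$. So $u$ is an invisible quasimode, contrary to the hypothesis.

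Now write $z=z_1+z_2$, with $z_1:=\mathbf{1}_{[s-\delta,s+\delta]}(\cA)z$. By (\ref{adm}), both $\|z_2\|$ and $\|\cB z_2\|$ are at most $C\|(\cA-s)z\|$. Since $\delta\|z_1\|\leq\|\cB z\|+\|\cB z_2\|$, we get (\ref{res}).

Finally, take a real $\chi\in C_c^\infty(0,1)$ with $\int\chi^2=1$, and let $z(t)\in\mathcal{F}_h(I)$. Apply (\ref{res}) to the Fourier transform in time of $\chi(t/T)z(t)$, and integrate in $s$. Plancherel's formula gives
\begin{equation}
T\|z(0)\|^2\leq\frac CT\|z(0)\|^2+C\int_0^T\|\cB z\|^2dt .\label{time}
\end{equation}
For large $T$ this is (\ref{obs}).
\end{proof}

\subsection{Filtered data}

\begin{proof}[Proof of Theorem \ref{Tobs}]
For $\gamma<4$, combine Propositions \ref{Pinv} and \ref{Pres}.

For the converse, let $\xi:=(\pi-\delta,0)$ and $E:=p(\xi)<4$. Take $u(n):=\chi(hn)e^{in\cdot\xi}$, with $0\neq\chi\in C_c^\infty(\Omega)$. Since $|\nabla p(\xi)|\leq2\delta$, for small $h$ we have $\partial_hu=0$ and $\|(P_h-E)u\|\leq C\delta h\|u\|$. Let $z_0$ be the unit vector proportional to $(P_h^{1/2}u,0)$, and let $s:=\sqrt E/h$. Then $\cB z_0=0$ and $\|(\cA-s)z_0\|\leq C\delta$.

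For small $h$, the vector $z_1:=\mathbf{1}_{[s-1,s+1]}(\cA)z_0$ lies in $\mathcal{F}_h([0,4])$, and $\|z_1-z_0\|\leq C\delta$. Applying (\ref{adm}) to $e^{it\cA}z_1-e^{its}z_0$ gives $\|\cB e^{it\cA}z_1\|\leq C(1+t)\delta$. As $\delta$ is arbitrary, (\ref{obs}) fails for every $T$ when $\gamma\geq4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tconv}.ii)]
Take $\omega:=\{\sd>\delta\}$. By Proposition \ref{Pres}, it suffices to show that, for small $\delta$, no Wigner measure with $E\in I$ vanishes over $\omega$. Suppose that $\mu$ does.

By strict convexity, a chord of $\Omega$ that avoids $\omega$ is short and nearly tangent to $\partial\Omega$, uniformly as $\delta\to0$. By Lemma \ref{Lray}, each $A(x)$ is then contained in two short arcs around the glancing points. For $\delta$ small, depending only on $\Omega$ and $I$, the union of these arcs has measure at most $\frac14|\Sigma|_\nu$.

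By Theorem \ref{Tmaj} and (\ref{countrat}), every $x\in K$ has a normal $m/|m|$ with $|m|\leq C_I$, and has an active channel. So $K$ lies in a finite set that does not depend on $\delta$ or $\mu$. By Lemma \ref{Lray}, two distinct points of this set are joined by a chord that avoids $\omega$. This is impossible for small $\delta$.
\end{proof}

\subsection{Two-grid data}

\begin{proof}[Proof of Corollary \ref{Ctwo}]
Write $P=P_1+P_2$, with $P_i:=\nabla_i^*\nabla_i$. Let $v$ be a finitely supported function on $\Z$ that is affine between consecutive points of $N\Z$. Consider a cell with end values $a\pm b$. It contributes $4|b|^2/N$ to $\la P_1v,v\ra$. Counting the ends with weight $1/2$, it contributes $N|a|^2+(N^2+2)|b|^2/(3N)$ to $\|v\|^2$. Moreover, the values of $P_1v$ are differences of consecutive slopes. Hence
\[
\la P_1v,v\ra\leq\kappa\|v\|^2,\qquad\|P_1v\|^2\leq\frac4N\la P_1v,v\ra,\qquad\kappa:=\frac{12}{N^2+2}.
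\]
If $u$ is a two-grid function, these inequalities apply to $u$ in each variable, and to $\nabla_iu$ in the other variable. Thus $2\la P_1P_2u,u\ra\leq\kappa\la Pu,u\ra$, and
\[
\la Pu,u\ra\leq2\kappa\|u\|^2,\qquad\|P_hu\|^2\leq\|Pu\|^2\leq(4/N+\kappa)\la Pu,u\ra .
\]
Both constants are less than $3$ when $N\geq3$. So two-grid data satisfy $\|h\cA z\|^2\leq3\|z\|^2$. If $\Pi$ is the orthogonal projection onto $\mathcal{F}_h([0,7/2])$, Chebyshev's inequality gives $\|\Pi z\|^2\geq\|z\|^2/7$.

Apply Propositions \ref{Pinv} and \ref{Pres} with $I=[0,15/4]$. If $h(|s|+1)\leq\sqrt{15/4}$, then (\ref{res}) holds for every $z$. For the other values of $s$ and small $h$, we have $\|\Pi z\|\leq\|(\cA-s)z\|$. So (\ref{res}) holds for all $z$ and $s$, with $\|\Pi z\|^2$ on the left. We deduce (\ref{time}) with $T\|\Pi z(0)\|^2\geq T\|z(0)\|^2/7$ on the left, and take $T$ large.
\end{proof}

\section{\label{Stools}Tools from Fourier analysis}

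\subsection{\label{sslayer}Proof of Proposition \ref{Player}}

Fix $\theta\in C_c^\infty(\mathcal{N})$ equal to $1$ near $\Sigma$. We divide $\theta$ by $q_h$, leaving a remainder whose kernel is concentrated outside the domain.

\begin{lemma}\label{Ldiv}
For every unit vector $\nu$, every $S\geq1$ and $h$ small, we have $\theta=q_hc+a$ with $a,c\in C_c^\infty(Q)$ and, for all $M$,
\[
|\check c(y)|\leq CS^{10}\la y\ra^{-4},\qquad|\check a(y)|\leq C_MS^8\la y\cdot\tau\ra^{-4}\sum_{l=1,2}\la y\cdot\nu-3lS\ra^{-M}.
\]
The constants do not depend on $\nu$, $S$ or $h$.
\end{lemma}

\begin{proof}
Let $\zeta$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. With the notation of (\ref{weier}), put
\[
\Theta:=\prod_\pm\big(1-e^{-3iS(\lambda-\lambda_\pm)}\big),\qquad a:=\theta\,\zeta(S^2\beta)(1-\Theta).
\]
We have
\[
1-\Theta=2\cos\big(3S\sqrt{-\beta}\big)e^{-3iS(\lambda-\alpha)}-e^{-6iS(\lambda-\alpha)} .
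\]
The entire function $t\mapsto\cos\sqrt{-t}$ is bounded, with all its derivatives, on every half-line $t\leq t_0$. Hence $a=\sum_{l=1,2}a_le^{-3ilS\lambda}$, with $|\partial_k^i\partial_\lambda^ja_l|\leq C_{ij}S^{2i}$. Integration by parts gives the bound on $\check a$.

The quotient is
\[
c=\frac{\theta}{\tilde q}\left(\frac{1-\zeta(S^2\beta)}{(\lambda-\alpha)^2+\beta}-\zeta(S^2\beta)\int_0^{3S}\!\!\int_0^{3S}e^{-i(t+t')(\lambda-\alpha)}\cos\big((t-t')\sqrt{-\beta}\big)\,dt\,dt'\right).
\]
In the first term $\beta\geq S^{-2}$, and in the second $\beta\leq2S^{-2}$. Each term is therefore $O(S^2)$, and each derivative costs at most a factor $CS^2$. Thus $\|c\|_{C^4}\leq CS^{10}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Player}]
Let $\Lambda:=\sup_{S\geq1}S^{-12}\ell(S)$, which is finite for each $h$. Let $V(n):=(1+|\sd(hn)|/\e)^{-13}|U(n)|$. A dyadic decomposition gives $\|V\|\leq C\Lambda$. For $S\geq\e^{-1/2}$ we have $\ell(S)\leq\|U\|\leq S$. So we assume $S_1\leq S\leq\e^{-1/2}$, where $S_1$ is a large constant.

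Let $|\sd(hn)|\leq S\e$, and let $\nu$ be the normal at a boundary point nearest to $hn$. Lemma \ref{Ldiv} and (\ref{eqU}) give
\begin{equation}
\theta(\e D)U(n)=c(\e D)(F-W)(n)+\sigma^2\sum_m\check a(\sigma m)U(n-m).\label{repr}
\end{equation}
Let $\mathcal{K}$ be the convolution with $\sigma^2\la\sigma m\ra^{-4}$. It is bounded on $\ell^2$, and Schur's test gives $\|\mathcal{K}|W|\|\leq C\sqrt\sigma\|W\|\leq C$. The first term of (\ref{repr}) is at most $CS^{10}\mathcal{K}(|F|+|W|)(n)$. Its $\ell^2$ norm is therefore $O(S^{10})$.

In the second term write $y=\sigma m$. We have $|\check a(y)|\leq CS^{12}\la y\ra^{-4}$ everywhere. By Young's inequality, the part $|y|>\e^{-1/2}$ has norm at most $CS^{12}\e\|U\|\leq CS^{12}$.

For $|y|\leq\e^{-1/2}$, (\ref{dist}) gives $|\sd(hn-\e y)/\e+y\cdot\nu|\leq S+C\leq2S$. If $U(n-m)\neq0$, it follows that $y\cdot\nu\leq2S$ and $\sd(hn-\e y)/\e\leq2S+|y\cdot\nu|$. With $M=26$ we obtain
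\[
|\check a(y)U(n-m)|\leq CS^8\la y\cdot\tau\ra^{-4}(S+|y\cdot\nu|)^{-26}|U(n-m)|\leq CS^{-1}\la y\ra^{-4}V(n-m).
\]
This part has norm at most $C\Lambda/S$.

Adding (\ref{ell}) and choosing $S_1$ large, we get $\ell(S)\leq CS^{12}+\Lambda/2$ for all $S\geq S_1$. Since $\ell$ is nondecreasing, $\Lambda\leq CS_1^{12}+\Lambda/2$, and the result follows.
\end{proof}

\subsection{An uncertainty lemma}

\begin{lemma}\label{Lriesz}
Let $\phi\not\equiv0$ be smooth and $2\pi$-periodic, and let $\phi(D)$ be the associated multiplier on $\ell^2(\Z)$. For $j\neq0$ and $\delta>0$ there is an integer $L$ with the following property. If $a\in\ell^2(\Z)$ vanishes on $[i,i+L)$ or on $(-i-L,-i]$ for some $0<i\leq|j|$, then
\[
|a_0|^2\leq\delta\|a\|^2+L\|\phi(D)a\|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples of norm one with $L\to\infty$. A weak limit $a$ satisfies $|a_0|^2\geq\delta$ and $\phi(D)a=0$, and it vanishes on a half-line. Up to a shift and a reflection, its Fourier series belongs to the Hardy space $H^2$ and vanishes on an arc. By the theorem of F. and M. Riesz it is zero, a contradiction.
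\end{proof}

\begin{thebibliography}{99}

\bibitem{BLR} C. Bardos, G. Lebeau, J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992).

\bibitem{BZ} N. Burq, M. Zworski, Geometric control in the presence of a black box, \emph{J. Amer. Math. Soc.} 17 (2004).

\bibitem{Er} S. Ervedoza, Resolvent estimates in controllability theory and applications to the discrete wave equation, \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (2009), Expos\'e II.

\bibitem{EZ} S. Ervedoza, E. Zuazua, The wave equation: control and numerics, in \emph{Control of Partial Differential Equations}, Lecture Notes in Math. 2048, Springer, 2012.

\bibitem{GL} P. G\'erard, \'E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, \emph{Duke Math. J.} 71 (1993).

\bibitem{Gl} R. Glowinski, Ensuring well-posedness by analogy; Stokes problem and boundary control for the wave equation, \emph{J. Comput. Phys.} 103 (1992).

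\bibitem{IZ} L. I. Ignat, E. Zuazua, Convergence of a two-grid algorithm for the control of the wave equation, \emph{J. Eur. Math. Soc.} 11 (2009).

\bibitem{InZ} J. A. Infante, E. Zuazua, Boundary observability for the space semi-discretizations of the 1-D wave equation, \emph{M2AN Math. Model. Numer. Anal.} 33 (1999).

\bibitem{La} R. E. Langer, On the zeros of exponential sums and integrals, \emph{Bull. Amer. Math. Soc.} 37 (1931).

\bibitem{Li} J.-L. Lions, Exact controllability, stabilization and perturbations for distributed systems, \emph{SIAM Rev.} 30 (1988).

\bibitem{Ma} F. Maci\`a, Wigner measures in the discrete setting: high-frequency analysis of sampling and reconstruction operators, \emph{SIAM J. Math. Anal.} 36 (2004).

\bibitem{Ma2} F. Maci\`a, The effect of group velocity in the numerical analysis of control problems for the wave equation, in \emph{Mathematical and Numerical Aspects of Wave Propagation, WAVES 2003}, Springer, 2003.

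\bibitem{MZ} A. Marica, E. Zuazua, Propagation of 1D waves in regular discrete heterogeneous media: a Wigner measure approach, \emph{Found. Comput. Math.} 15 (2015).

\bibitem{MS} H. Martini, K. J. Swanepoel, Antinorms and Radon curves, \emph{Aequationes Math.} 72 (2006).

\bibitem{MBH} D. J. Mason, M. F. Borunda, E. J. Heller, Husimi maps in lattices, arXiv:1206.1013.

\bibitem{Mi05} L. Miller, Controllability cost of conservative systems: resolvent condition and transmutation, \emph{J. Funct. Anal.} 218 (2005).

\bibitem{Mi12} L. Miller, Resolvent conditions for the control of unitary groups and their approximations, \emph{J. Spectr. Theory} 2 (2012).

\bibitem{RTTT} K. Ramdani, T. Takahashi, G. Tenenbaum, M. Tucsnak, A spectral approach for the exact observability of infinite-dimensional systems with skew-adjoint generator, \emph{J. Funct. Anal.} 226 (2005).

\bibitem{Z99} E. Zuazua, Boundary observability for the finite-difference space semi-discretizations of the 2-D wave equation in the square, \emph{J. Math. Pures Appl.} 78 (1999).

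\bibitem{Z05} E. Zuazua, Propagation, observation, and control of waves approximated by finite difference methods, \emph{SIAM Rev.} 47 (2005).

\end{thebibliography}

\end{document}
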